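\documentclass[11pt]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\LL}{\mathbb L}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ba}{\mathsf a}
\newcommand{\bb}{\mathsf b}
\newcommand{\bc}{\mathsf c}
\newcommand{\bd}{\mathsf d}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

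\title{The structure of the Lagrange spectrum in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the structure of the Lagrange spectrum for simultaneous approximation, and for one linear form, in every dimension $d\ge2$ and for every norm. The spectrum consists of an interval $[0,c_H)$, possibly the point $c_H$, and a countable set of larger values attained only by bases of number fields of degree $d+1$. So there is always a Hall ray, and the fractal transition region of the classical spectrum is absent. The countable part is nonempty for the Euclidean norm in the plane. For every $c$, the vectors with Lagrange constant exactly $c$ have the same Hausdorff dimension as those with constant at least $c$. For $m\times n$ matrices with arbitrary norms we also obtain a Hall ray, together with the first-order asymptotics of the dimension of the level sets.
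\end{abstract}

\maketitle

\section{Introduction}

Fix $m,n\ge1$ and norms on $\R^m$ and $\R^n$. Let $M$ be the space of real $m\times n$ matrices. The \emph{Lagrange constant} of $\Theta\in M$ is
\[
\ell(\Theta)=\liminf_{q\in\Z^n,\ \|q\|\to\infty}\ \|q\|^n\min_{p\in\Z^m}\|\Theta q-p\|^m ,
\]
and the \emph{Lagrange spectrum} is $\LL=\ell(M)$. It contains $0$, and $c_{\max}=\sup\LL$ is finite. The case $n=1$ is simultaneous approximation, and the case $m=1$ is that of one linear form. Since the spectrum is often defined through reciprocals, an interval $[0,c)\subset\LL$ is called a \emph{Hall ray}. We write $\dim$ for Hausdorff dimension, with $\dim\emptyset=0$.

The classical spectrum, with $m=n=1$, has three parts. Above $1/3$ it is discrete and comes from quadratic irrationals, by Markov's theorem. It contains an interval starting at $0$ \cite{Hall}, which ends at Freiman's constant $0.2208\ldots$ \cite{Freiman}. In between lies a complicated fractal region \cite{Moreira}.

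\subsection{Previous results}
From now on $m+n\ge3$. The best results known to us are the following.
\begin{itemize}
\item For $n=1$, Akhunzhanov and Moshchevitin \cite{AM,Akh} showed that $\LL$ meets certain short windows near $0$. For the Euclidean norm, Ward \cite{Ward} shortened the windows and bounded from below the dimension of the set of vectors whose constant lies in a window.
\item Kleinbock \cite[Theorem 1.1]{Kl} proved that $\LL$ is always dense in $[0,c_{\max}]$.
\item Cheung, Wang and Zhang \cite{CWZ} proved that there is a Hall ray, with uncountable level sets, for $(m,n)=(2,1)$ and every norm. For $m=n$ and supremum norms, Ward \cite[Theorem 7.1]{Ward} obtained a Hall ray from the classical one by using scalar matrices.
\item Simmons \cite[Theorem 1.3]{Sim} proved that, as $c\to0$,
\begin{equation}\label{eq:simmons}
\dim\{\ell\ge c\}=mn-\frac{V_mV_n}{2\zeta(m+n)}\,\frac{mn}{m+n}\,c+o(c),
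\end{equation}
where $V_m$ and $V_n$ are the volumes of the two unit balls.
\end{itemize}

For simultaneous approximation in dimension $d\ge3$ it was not known whether $\LL$ is uncountable. This is a question of Moshchevitin \cite[Question 1]{Ward}. Cheung, Wang and Zhang ask for a Hall ray in every dimension, and ask whether the dimension of the level sets $\{\ell=c\}$ tends to $d$ as $c\to0$. They also leave open whether, for $d=2$, the spectrum is an interval, or has a further dense part in which countable and uncountable pieces might alternate. We answer these questions.

\subsection{Results}
If $\min(m,n)=1$, then $\Theta$ is a vector $(\theta_1,\dots,\theta_d)$ with $d=\max(m,n)$. We call it a \emph{field basis} if $1,\theta_1,\dots,\theta_d$ is a basis of a number field over $\Q$. There are only countably many field bases.

\begin{mainthm}\label{thm:A}
Let $\min(m,n)=1$ and $d=\max(m,n)\ge2$, with arbitrary norms. Put
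\[
c_H=\sup\{\ell(\Theta):\Theta\text{ is not a field basis}\}.
\]
\begin{enumerate}
\item We have $c_H>0$ and $[0,c_H)\subset\LL$. Each $c\in(0,c_H)$ is attained by uncountably many vectors in every nonempty open set.
\item The set $\LL\cap(c_H,c_{\max}]$ is countable, and dense in $(c_H,c_{\max}]$.
\item For every $c>0$ we have $\dim\{\ell=c\}=\dim\{\ell\ge c\}$.
\end{enumerate}
\end{mainthm}

The substance is in (1) and (3), since (2) follows from the definition of $c_H$ and Kleinbock's theorem. For $d=1$ the same definition gives $c_H=1/3$. So Theorem~\ref{thm:A} says that for $d\ge2$ the analogues of Freiman's constant and of Markov's constant $1/3$ coincide. For $d=1$, the equality in (3) was proved by Moreira and Villamil \cite{MV} for $c$ in the closure of the interior of the spectrum, and it fails in the gaps below $1/3$.

\begin{mainthm}\label{thm:B}
Let $m+n\ge3$, with arbitrary norms.
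\begin{enumerate}
\item If the entries of $\Theta$ are algebraically independent over $\Q$, then $[0,\ell(\Theta)]\subset\LL$. In particular $\LL$ contains a Hall ray.
\item If $c>0$ and $\dim\{\ell\ge c\}>mn-1$, then $\dim\{\ell=c\}=\dim\{\ell\ge c\}$. Hence
\[
\dim\{\ell=c\}=mn-\frac{V_mV_n}{2\zeta(m+n)}\,\frac{mn}{m+n}\,c+o(c)\qquad(c\to0).
\]
\end{enumerate}
\end{mainthm}

The countable part in Theorem~\ref{thm:A} does occur. For the Euclidean norm in the plane, $c_{\max}=2/\sqrt{23}$ by a theorem of Davenport and Mahler \cite{DM}. Let $\vartheta$ be the real root of $\vartheta^3=\vartheta+1$.

\begin{mainthm}\label{thm:C}
Let $(m,n)=(2,1)$, with the Euclidean norm on $\R^2$ and the absolute value on $\R$. There is $c_1<2/\sqrt{23}$ such that, whenever $\ell(\Theta)>c_1$, the numbers $1,\theta_1,\theta_2$ form a basis of $\Q(\vartheta)$. Hence $c_H<c_{\max}$ and $\LL$ is not an interval. The last sentence also holds for all norms sufficiently close to the Euclidean norm.
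\end{mainthm}

We do not compute $c_H$. We also do not know whether $c_H\in\LL$, whether $\dim\{\ell=c\}>0$ for every $c<c_H$, or whether $c_H<c_{\max}$ for every norm.

\subsection{Method}
We use the diagonal flow on the space of lattices. Take a bounded orbit with Lagrange constant greater than $c$. We try to insert into it a detour that comes very close to the level $c$ without crossing it. If this is always possible, then infinitely many detours give Lagrange constant exactly $c$. If it is impossible, then the orbits that stay above the level $c$ and are available as detours stay a definite distance above it. They therefore form a set that is closed under splicing of orbits. Our main step is a rigidity theorem: for $m+n\ge3$, compact sets with this property exist only for algebraic reasons. For $m=n=1$ they are plentiful, because every horseshoe is one.

The noncompact centralizer of the flow was exploited for this problem by Kleinbock \cite{Kl}, and concatenation of orbits with control of the centralizer coordinate appears in \cite{CWZ}. The group $H$ of Section~\ref{sec:rigidity} is in the spirit of Brin's transitivity group \cite{Brin}. The way we exclude root subgroups from $H$ goes back to the isolation theorems in \cite{CSD,LW}. Theorem~\ref{thm:C} is an application of the classical isolation technique of Davenport and Rogers \cite{DR}.

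\section{Dynamical formulation}\label{sec:setup}

Let $N=m+n\ge3$, let $G=\SL_N(\R)$, and let $X=G/\SL_N(\Z)$ be the space of unimodular lattices in $\R^N$. By Mahler's criterion, a subset of $X$ is relatively compact if and only if the nonzero vectors of its lattices are bounded away from $0$. We write vectors as $\xi=(\xi',\xi'')\in\R^m\oplus\R^n$, and matrices in the corresponding block form $k=\left(\begin{smallmatrix}\ba&\bb\\ \bc&\bd\end{smallmatrix}\right)$. Put
\[
g_t=\begin{pmatrix}e^{nt/N}I&0\\0&e^{-mt/N}I\end{pmatrix},\quad
u(A)=\begin{pmatrix}I&A\\0&I\end{pmatrix},\quad
v(B)=\begin{pmatrix}I&0\\B&I\end{pmatrix},\quad
x_\Theta=u(\Theta)\Z^N .
\]
The map $k\mapsto g_tkg_{-t}$ multiplies $\bb$ by $e^t$ and $\bc$ by $e^{-t}$.

Let $U=u(M)$. Let $P\subset G$ be the group of block lower triangular matrices, which is the stabilizer of $\Pi=0\oplus\R^n$. Let $Z\subset G$ be the group of block diagonal matrices. It commutes with $g_t$ and normalizes $U$. For a block triangular $p\in G$, let $\hat p\in Z$ be its block diagonal part. If $p\in P$, then $g_tpg_{-t}\to\hat p$ as $t\to\infty$.

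Let $|\cdot|$ be the Frobenius norm on matrices. For a subgroup $S\subset G$ put
\[
S_\delta=\{s\in S:|s-I|<\delta,\ |s^{-1}-I|<\delta\}.
\]
Then
\begin{equation}\label{eq:contract}
g_tP_\delta g_{-t}\subset P_\delta,\qquad g_{-t}U_\delta g_t\subset U_\delta\qquad(t\ge0).
\end{equation}
The multiplication maps $P\times U\to G$ and $U\times P\to G$ are diffeomorphisms onto open sets. So every $k$ near $I$ can be written both as $pu$ and as $u'p'$, with $p,p'\in P$ and $u,u'\in U$ near $I$.

Let $\phi:X\to(0,\infty)$ be any continuous function such that $\{\phi\ge c\}$ is compact for every $c>0$. Put
\[
\ell_\phi(\Theta)=\liminf_{t\to\infty}\phi(g_tx_\Theta),\qquad
\mu^+(x)=\inf_{t\ge0}\phi(g_tx),\qquad \mu(x)=\inf_{t\in\R}\phi(g_tx).
\]
Dani's correspondence \cite{Dani}, in the form \cite[Proposition 1.2]{Kl}, states that
\begin{equation}\label{eq:dani}
\ell=\ell_\phi\qquad\text{for}\qquad \phi(x)=\min_{\xi\in x\setminus\{0\}}\max(\|\xi'\|,\|\xi''\|)^N .
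\end{equation}
The choice $\phi=1/(1+F)$ covers the general height functions $F$ of \cite{CWZ}.

\begin{definition}
Let $\delta>0$. A set $Y\subset X$ is \emph{$\delta$-splice-closed} if $g_tY=Y$ for all $t\in\R$ and
\[
y\in Y,\quad u\in U_\delta,\quad p\in P_\delta,\quad puy\in Y\quad\Longrightarrow\quad uy\in Y .
\]
A lattice $x$ is \emph{trapped} if $Px$ meets a compact set that is $\delta$-splice-closed for some $\delta>0$.
\end{definition}

By \eqref{eq:contract}, the orbit of $uy$ follows that of $y$ in the past and that of $puy$ in the future. So this is a form of local product structure. The closure of a $\delta$-splice-closed set is $\delta$-splice-closed, because $P_\delta U_\delta$ is open and the factors $p,u$ depend continuously on $pu$. Whether $x$ is trapped depends only on $Px$, and does not involve $\phi$.

\begin{theorem}[Rigidity]\label{thm:rigidity}
Suppose that $x_\Theta$ is trapped.
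\begin{enumerate}
\item[(a)] The entries of $\Theta$ are algebraically dependent over $\Q$.
\item[(b)] If $\min(m,n)=1$, then $\Theta$ is a field basis.
\end{enumerate}
\end{theorem}

\begin{theorem}[Realization]\label{thm:realization}
Let $c>0$, and suppose that the set
\[
\mathcal S=\{\Theta\in M:\ \ell_\phi(\Theta)>c\text{ and }x_\Theta\text{ is not trapped}\}
\]
is nonempty. Then for every nonempty open $O\subset M$, the set $\{\Theta\in O:\ell_\phi(\Theta)=c\}$ is uncountable and has Hausdorff dimension at least $\dim\mathcal S$.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
Take $\phi$ as in \eqref{eq:dani}, and let $\mathcal E=\{\Theta:x_\Theta\text{ is trapped}\}$. By Theorem~\ref{thm:rigidity}, $\mathcal E$ lies in the set of matrices with algebraically dependent entries. That set is a countable union of proper algebraic subsets, so it has dimension at most $mn-1$. If $\min(m,n)=1$, then $\mathcal E$ consists of field bases and is countable.

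The set $\{\ell>0\}$ has dimension $mn$ by Schmidt's theorem \cite{Sch}, so it contains matrices with algebraically independent entries. Parts (1) of both theorems now follow from Theorem~\ref{thm:realization}. Theorem~\ref{thm:A}(2) was explained in the introduction.

Suppose that $\dim\{\ell\ge c\}>\dim\mathcal E$. We have $\{\ell\ge c\}\subset\{\ell=c\}\cup\mathcal S\cup\mathcal E$, and $\dim\mathcal S\le\dim\{\ell=c\}$ by Theorem~\ref{thm:realization}. Hence $\dim\{\ell=c\}=\dim\{\ell\ge c\}$. Together with \eqref{eq:simmons}, this proves Theorem~\ref{thm:B}(2). It also proves Theorem~\ref{thm:A}(3), which is trivial when $\dim\{\ell\ge c\}=0$.
\end{proof}

\section{Rigidity of splice-closed sets}\label{sec:rigidity}

\subsection{Periodic lattices}
Call $h\in P$ \emph{hyperbolic} if all eigenvalues of its upper left block have modulus greater than $1$, and all eigenvalues of its lower right block have modulus less than $1$. Then $\Pi$ is the stable subspace of $h$. Call a lattice \emph{periodic} if it is fixed by a hyperbolic element of $P$. This property of $x$ depends only on $Px$. It is the analogue of having an eventually periodic continued fraction.

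A subspace of $\R^N$ is \emph{$x$-rational} if it is spanned by vectors of the lattice $x$.

\begin{lemma}\label{lem:pisot}
Let $n=1$. Let $h\in G$ fix a lattice $x$ and have eigenvalues $\lambda_1,\dots,\lambda_N$, with $|\lambda_N|<1$ and $|\lambda_i|>1$ for $i<N$.
\begin{enumerate}
\item[(a)] The characteristic polynomial of $h$ is irreducible over $\Q$. Hence the only $h$-invariant $x$-rational subspaces are $0$ and $\R^N$.
\item[(b)] The quotients $\lambda_i/\lambda_j$ with $i\ne j$ are pairwise distinct and different from $1$.
\item[(c)] If $h$ is a hyperbolic element of $P$ and $x=x_\Theta$, then $1,\theta_1,\dots,\theta_m$ is a basis of $\Q(\lambda_N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The polynomial has integer coefficients. Each nonconstant monic integer factor has constant term $\pm1$, and so must have the simple root $\lambda_N$ among its roots.

(b) The eigenvalues are distinct by (a). Suppose that $\lambda_i\lambda_l=\lambda_j\lambda_k$ with $i\ne j$ and $(i,j)\ne(k,l)$. Then $i\ne k$. After applying a Galois automorphism we may assume that $i=N$. Then $|\lambda_j\lambda_k|>1$. But $|\lambda_N\lambda_l|\le1$, because the product of all the eigenvalues is $1$.

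(c) The vector $(-\Theta,1)$ is an eigenvector of the integer matrix $u(-\Theta)hu(\Theta)$ for the simple eigenvalue $\lambda_N$. So its entries lie in $\Q(\lambda_N)$, which has degree $N$. The smallest rational subspace containing this vector is invariant, and so equals $\R^N$. Thus the entries are linearly independent over $\Q$.
\end{proof}

\subsection{The symmetry group}
We first pass to a splice-closed set in which every small displacement along $Z$ is a symmetry of the whole set.

\begin{proposition}\label{prop:H}
Let $x$ be trapped. There are $\delta>0$, a compact $\delta$-splice-closed set $Y$ meeting $Px$, and a closed connected subgroup $H\subset Z$ containing all $g_t$, such that $HY=Y$ and
\begin{equation}\label{eq:H}
y\in Y,\quad p\in P_\delta,\quad py\in Y\quad\Longrightarrow\quad\hat p\in H .
\end{equation}
\end{proposition}

\begin{proof}
Let $Y_1$ be a compact $\delta$-splice-closed set meeting $Px$, and put $K=\overline{Y_1\cap Px}$. Call a closed flow-invariant set $Y'\subset Y_1$ \emph{saturated} if $Y_1\cap UY'=Y'$. Saturated sets are $\delta$-splice-closed, and intersections of saturated sets are saturated. By compactness and Zorn's lemma, there is a set $Y_2$ that is minimal among the saturated sets meeting $K$.

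The set $Y_2$ meets $Px$. Indeed, if $y\in Y_2\cap K$, then $puy\in Y_1\cap Px$ for some $p\in P_\delta$ and $u\in U_\delta$. Hence $uy\in Y_1$, and so $uy\in Y_2\cap Px$.

We claim that $Y_2\cap z^{-1}Y_2$ is saturated for each $z\in Z_\delta$. It is closed and flow-invariant. Let $y,zy\in Y_2$, and let $uy\in Y_1$ with $u\in U$. Then $uy\in Y_2$, and we must show that $zuy\in Y_2$. Replacing $y$ by $g_{-t}y$ and $u$ by $g_{-t}ug_t$ with $t$ large, we may assume that $u'=zuz^{-1}$ lies in $U_\delta$. The points $zy$ and $z^{-1}u'(zy)=uy$ lie in $Y_2$, and $z^{-1}\in P_\delta$. Splicing gives $zuy=u'(zy)\in Y_2$, as claimed.

Put $Y=\overline{Y_2\cap Px}$ and $H_1=\{z\in Z:zY_2=Y_2\}$. The set $Y_2\cap Px$ is $\delta$-splice-closed, and hence so is $Y$. The group $H_1$ is closed, contains all $g_t$, and preserves $Y$.

Suppose that $y,zy\in Y$ with $z\in Z_\delta$. Since $Y\subset Y_2\cap K$, the saturated sets $Y_2\cap z^{-1}Y_2$ and $Y_2\cap zY_2$ meet $K$, at $y$ and $zy$ respectively. By minimality both equal $Y_2$. So $z\in H_1$.

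Now suppose that $y,py\in Y$ with $p\in P_\delta$. If $y'$ is a limit point of $g_ty$ as $t\to\infty$, then $y',\hat py'\in Y$. Since $\hat p\in Z_\delta$, we get $\hat p\in H_1$. Finally, let $H$ be the identity component of the Lie group $H_1$, and decrease $\delta$ so that $H_1\cap Z_\delta\subset H$.
\end{proof}

For the rest of this section, $Y$, $H$ and $\delta$ are as in Proposition~\ref{prop:H}, and $\fh$ is the Lie algebra of $H$. By Mahler's criterion,
\begin{equation}\label{eq:mahler}
\inf\{|z\xi|:\ z\in H,\ \xi\in y\setminus\{0\},\ y\in Y\}>0 .
\end{equation}

\begin{lemma}\label{lem:factors}
There is $\rho>0$ such that, if $k=\left(\begin{smallmatrix}\ba&\bb\\ \bc&\bd\end{smallmatrix}\right)\in G_\rho$ and $y,ky\in Y$, then
\[
u(\ba^{-1}\bb)y\in Y,\qquad v(\bd^{-1}\bc)y\in Y,\qquad \diag(\ba,\ \bd-\bc\ba^{-1}\bb)\in H .
\]
\end{lemma}

\begin{proof}
Choose $\rho$ with $G_\rho\subset P_\delta U_\delta\cap U_\delta P_\delta$. Write $k=pu$. Then $u=u(\ba^{-1}\bb)$ and $\hat p=\diag(\ba,\bd-\bc\ba^{-1}\bb)$. Splicing gives $uy\in Y$, and then \eqref{eq:H} gives $\hat p\in H$.

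Next write $k=u'q$ with $u'\in U_\delta$ and $q\in P_\delta$. Then $q=\hat q\,v(\bd^{-1}\bc)$. Since $y=q^{-1}u'^{-1}(ky)$, splicing gives $qy=u'^{-1}ky\in Y$. By \eqref{eq:H} we have $\hat q\in H$, and so $v(\bd^{-1}\bc)y=\hat q^{-1}qy\in Y$.
\end{proof}

The next lemma is a version of the Anosov closing lemma.

\begin{lemma}\label{lem:closing}
There are $r,T_0>0$ with the following property. Let $h=kg_T$ fix a point $w\in Y$, where $k\in G_r$ and $T\ge T_0$. Then there is $C\in M$ with $|C|\le\delta e^{-T}$ such that $u(C)w\in Y$, and $u(C)hu(-C)$ is a hyperbolic element of $P$ whose block diagonal part lies in $H$.
\end{lemma}

\begin{proof}
If $r$ is small, then for $|A|\le r$ and $k\in G_r$ we can write $u(A)k=p_Au(\psi(A))$ with $p_A\in P_\delta$ and $|\psi(A)|<\delta$, and $\psi$ is Lipschitz uniformly in $k$. For large $T$, the map $f=e^{-T}\psi$ is therefore a contraction of the ball $\{|A|\le r\}$ into itself. It satisfies
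\begin{equation}\label{eq:closing}
u(A)h=p_Au(\psi(A))g_T=p_Ag_Tu(f(A)).
\end{equation}
If $u(A)w\in Y$, then both $g_Tw$ and $p_Au(\psi(A))g_Tw=u(A)w$ lie in $Y$. Splicing gives $u(\psi(A))g_Tw\in Y$, that is, $u(f(A))w\in Y$.

So $f$ preserves the closed set $\{A:|A|\le r,\ u(A)w\in Y\}$, which contains $0$. This set therefore contains the fixed point $C$ of $f$, and $|C|\le\delta e^{-T}$. By \eqref{eq:closing}, $u(C)hu(-C)=p_Cg_T$, which is hyperbolic if $T_0$ is large. It fixes $w'=u(C)w$. Applying \eqref{eq:H} to the points $g_Tw'$ and $p_Cg_Tw'=w'$ gives $\hat p_C\in H$.
\end{proof}

\begin{lemma}\label{lem:abelian}
If $n=1$, then $\fh$ is abelian and contains no nonzero nilpotent matrix.
\end{lemma}

\begin{proof}
Since $Y$ is compact, it contains orbit segments of arbitrarily great length whose endpoints are arbitrarily close. So Lemma~\ref{lem:closing} gives a point $w'\in Y$ fixed by a hyperbolic $h'\in P$ whose block diagonal part $\eta$ lies in $H$. The point $g_tw'$ is fixed by $g_th'g_{-t}$, which tends to $\eta$. Hence $\eta$ fixes a limit point $y_*\in Y$ of $g_tw'$, and Lemma~\ref{lem:pisot} applies to $\eta$.

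Choose an eigenbasis $e_1,\dots,e_N$ of $\C^N$ for $\eta$ that is permuted by complex conjugation, and write $\overline{e_i}=e_{\bar\imath}$. Let $f_1,\dots,f_N$ be the dual basis, and let $E_{ij}$ be the map $\xi\mapsto f_j(\xi)e_i$. The complexification $\fh_\C$ is invariant under conjugation by $\eta$. By Lemma~\ref{lem:pisot}(b), either $\fh_\C$ is diagonal in this basis, which proves the lemma, or it contains some $E_{ij}$ with $i\ne j$. Suppose the latter. Then $\fh_\C$ also contains $\overline{E_{ij}}=E_{\bar\imath\bar\jmath}$.

Write $\R^N=W_1\oplus W_2$, where the complexification of $W_1$ is spanned by $e_i$ and $e_{\bar\imath}$, and that of $W_2$ by the remaining eigenvectors. By Minkowski's convex body theorem, $y_*$ contains nonzero vectors $\xi=\xi_1+\xi_2$ with $\xi_1\in W_1$ and with $\xi_2\in W_2$ arbitrarily small. We show that $\xi_2\in\overline{H\xi}$, which contradicts \eqref{eq:mahler}.

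If $j=\bar\imath$, then $E_{ij}$ and $E_{ji}$ generate the complexification of $\mathfrak{sl}(W_1)$. So $H$ contains the group $\SL(W_1)\cong\SL_2(\R)$, acting trivially on $W_2$, and this group makes $\xi_1$ arbitrarily small.

If $j\ne\bar\imath$, then for each $s\in\C$ the matrix $\nu=sE_{ij}+\bar sE_{\bar\imath\bar\jmath}$ lies in $\fh$ and has square zero. Thus
\[
\exp(\nu)\xi=\xi+2\operatorname{Re}\bigl(sf_j(\xi)e_i\bigr).
\]
The vectors of $y_*$ in $\ker f_j$ span a proper $\eta$-invariant subspace, so $f_j(\xi)\ne0$ by Lemma~\ref{lem:pisot}(a). Hence $\exp(\nu)\xi=\xi_2$ for a suitable $s$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rigidity}}
Taking the dual lattice and interchanging the two blocks of coordinates carries $g_t$, $P$, $U$ and $x_\Theta$ for the pair $(m,n)$ to $g_t$, $P$, $U$ and $x_{-\Theta^{\mathsf T}}$ for the pair $(n,m)$. So in (b) it suffices to treat $n=1$.

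Suppose first that $x_\Theta$ is periodic. Then $u(-\Theta)\Pi$, the graph of $-\Theta$, is the stable subspace of an integer matrix. So the entries of $\Theta$ are algebraic, and (a) holds. Lemma~\ref{lem:pisot}(c) gives (b).

Suppose from now on that $x_\Theta$ is trapped and not periodic. We prove (a), and we reach a contradiction when $n=1$.

Apply Proposition~\ref{prop:H} to $x_\Theta$ and take $x\in Y\cap Px_\Theta$. Choose $y\in Y$ and times $\tau_0<\tau_1<\cdots$ tending to infinity with
\[
g_{\tau_j}x=k_jy,\qquad k_j=\begin{pmatrix}\ba_j&\bb_j\\ \bc_j&\bd_j\end{pmatrix}\longrightarrow I .
\]
Choose $\rho_1>0$ such that $u(A)v(-B)\in G_\rho$ whenever $|A|,|B|<\rho_1$, and put
\[
E^+=\{A:|A|<\rho_1,\ u(A)y\in Y\},\qquad E^-=\{B:|B|<\rho_1,\ v(B)y\in Y\}.
\]
By Lemma~\ref{lem:factors}, there is an open neighbourhood $\mathcal O\subset G_\rho$ of $I$ such that
\begin{equation}\label{eq:Epm}
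k\in\mathcal O,\quad ky\in Y\quad\Longrightarrow\quad \ba^{-1}\bb\in E^+,\quad \bd^{-1}\bc\in E^- .
\end{equation}
After discarding finitely many indices and moving $x$ along its orbit, we may assume that $\tau_0=0$, and that $k_j\in\mathcal O$ and $k_0k_j^{-1}\in G_r$ for all $j$. The elements
\[
h_j=k_0k_j^{-1}g_{\tau_j}
\]
fix $x$. For large $j$, Lemma~\ref{lem:closing} gives matrices $C_j\to0$ such that
\begin{equation}\label{eq:Cj}
u(C_j)x\in Y,\qquad u(C_j)h_ju(-C_j)\text{ is a hyperbolic element of }P.
\end{equation}
In particular, the stable subspace of $h_j$ is $\Pi_j=u(-C_j)\Pi$.

\step{Step 1: both $E^+$ and $E^-$ accumulate at $0$.}
By \eqref{eq:Epm}, it suffices to show that $\bb_j\ne0$ and $\bc_j\ne0$ for all large $j$.

Suppose that $\bb_j=0$ for all $j$ in an infinite set $J$. Take $i,j\in J$ with $j$ much larger than $i$. Then $k_ik_j^{-1}g_{\tau_j-\tau_i}$ is a hyperbolic element of $P$ that fixes $g_{\tau_i}x$. So $x_\Theta$ is periodic, contrary to our assumption.

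Suppose that $\bc_j=0$ for all $j$ in an infinite set $J$. Take $i,j\in J$ with $j$ much larger than $i$. Then $h=k_j^{-1}g_{\tau_j-\tau_i}k_i$ fixes $y$ and is block upper triangular, and $\hat h$ is hyperbolic. For $l\in J$, the element $g_{-\tau_l}(k_lhk_l^{-1})g_{\tau_l}$ fixes $x$. It tends to $\hat h$ as $l\to\infty$, because $k_lhk_l^{-1}$ is block upper triangular and tends to $h$. So $\hat h$ fixes $x$, and again $x_\Theta$ is periodic.

\step{Step 2: elements of $\fh$.}
Let $A\in E^+$ and $B\in E^-$. The matrix
\[
u(A)v(-B)=\begin{pmatrix}I-AB&A\\-B&I\end{pmatrix}
\]
maps $v(B)y\in Y$ to $u(A)y\in Y$. By Lemma~\ref{lem:factors},
\begin{equation}\label{eq:holonomy}
\diag\bigl(I-AB,\ I+B(I-AB)^{-1}A\bigr)\in H .
\end{equation}
Put $\sigma(A,B)=\diag(AB,-BA)$. By Step 1, we can let $B\to0$ along a sequence in $E^-\setminus\{0\}$ for which $B/|B|$ has a limit $B_*\neq0$. Along this sequence, the element \eqref{eq:holonomy} equals $I-|B|\,(\sigma(A,B_*)+o(1))$. Since $H$ is closed, it follows that $\sigma(A,B_*)\in\fh$. In the same way we choose a limit direction $A_*\ne0$ of $E^+$ at $0$. By linearity,
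\begin{equation}\label{eq:sigma}
\sigma(A,B_*)\in\fh\quad(A\in\operatorname{span}E^+),\qquad
\sigma(A_*,B)\in\fh\quad(B\in\operatorname{span}E^-).
\end{equation}

\step{Step 3: $E^+$ does not span $M$.}
Suppose that it does. A lattice is Zariski dense in $\R^N$. So we can choose $\xi\in y$ such that $B_*\xi'\ne0$ and, if $n\ge2$, such that $B_*\xi'$ and $\xi''$ are linearly independent. Choose a row vector $f$ of length $n$ with $fB_*\xi'=1$ and, if $n\ge2$, with $f\xi''=0$. Then $\nu=\sigma(\xi'f,B_*)$ lies in $\fh$, and $\nu(\xi',0)=(\xi',0)$.

If $n\ge2$, then $\nu(0,\xi'')=0$, and so
\[
g_t\exp(-t\nu)\,\xi=e^{-mt/N}\xi .
\]
If $n=1$, then $\nu(0,\xi'')=-(0,\xi'')$, and so
\[
g_t\exp(-t\nu/2)\,\xi=e^{(1/N-1/2)t}\xi .
\]
Since $N\ge3$, in both cases the right side tends to $0$ as $t\to\infty$. This contradicts \eqref{eq:mahler}.

\step{Step 4: proof of (a).}
Up to sign, the Pl\"ucker coordinates of the $n$-plane $u(-A)\Pi$ are the minors of $A$ of all sizes, including the empty minor $1$. The entries of $A$ are among them. So by Step 3, the Pl\"ucker vectors of the planes $u(-A)\Pi$ with $A\in E^+$ lie in a proper subspace of $\bigwedge^n\R^N$.

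For large $j$ we have $u(C_j)k_0\in\mathcal O$ and $u(C_j)k_0y\in Y$. By \eqref{eq:Epm}, $u(C_j)k_0\in Pu(A)$ for some $A\in E^+$, and hence $\Pi_j=k_0u(-A)\Pi$. So the Pl\"ucker vectors of the planes $\Pi_j$, for large $j$, span a proper subspace $\mathcal W$ of $\bigwedge^n\R^N$. Since $\Pi_j\to\Pi$, the Pl\"ucker vector of $\Pi$ lies in $\mathcal W$.

Write $x=pu(\Theta)\Z^N$ with $p\in P$, and use the columns of $pu(\Theta)$ as a basis of $\R^N$. In this basis each $h_j$ is an integer matrix. So its stable subspace $\Pi_j$ is defined over the real algebraic numbers, and hence so is $\mathcal W$. In the same basis, $\Pi$ becomes $u(-\Theta)\Pi$. Therefore the minors of $\Theta$ satisfy a nontrivial linear relation with algebraic coefficients. The minors are linearly independent as polynomials in the entries. So the entries of $\Theta$ are algebraically dependent over $\overline\Q$, and hence over $\Q$.

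\step{Step 5: a contradiction when $n=1$.}
Now $A_*$ is a column and the elements of $E^-$ are rows. If $B\in\operatorname{span}E^-$ and $BA_*=0$, then $\sigma(A_*,B)$ is nilpotent. By \eqref{eq:sigma} and Lemma~\ref{lem:abelian} it is zero, so $B=0$. Thus the functional $B\mapsto BA_*$ is injective on $\operatorname{span}E^-$. It follows that
\[
\operatorname{span}E^-=\R B_*,\qquad B_*A_*\ne0 .
\]
Put $W=\ker\sigma(A_*,B_*)=\ker B_*\oplus0$. This space has dimension $m-1\ge1$. Since $\sigma(A_*,B_*)\in\fh$ and $H$ is abelian, $H$ preserves $W$.

By \eqref{eq:Epm}, each $\bc_j$ is a multiple of $B_*$. So $k_j(\xi',0)=(\ba_j\xi',0)$ for $(\xi',0)\in W$. By the last assertion of Lemma~\ref{lem:factors}, $k_j$ agrees on $W$ with an element of $H$. The same is then true of $h_j$. Hence the $h_j$ preserve $W$, and their restrictions to $W$ commute.

Let $i$ and $j$ be large. By \eqref{eq:Cj}, Lemma~\ref{lem:pisot} applies to $h_i$ and $h_j$. The smallest $x$-rational subspace containing $W$ is nonzero and $h_i$-invariant, so it is $\R^N$. The kernel of $h_ih_j-h_jh_i$ is $x$-rational and contains $W$. Therefore $h_i$ and $h_j$ commute on all of $\R^N$.

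Fix a large $i$. For large $j$, the line $\Pi_j=\R(-C_j,1)$ is an eigenspace of $h_j$. So it is one of the finitely many eigenlines of $h_i$. Thus $C_j$ takes only finitely many values. Since $C_j\to0$, we get $C_j=0$ for large $j$. By \eqref{eq:Cj}, $x$ is periodic. This contradiction proves (b). \qed

\section{Realizing a prescribed constant}\label{sec:realization}

In this section we prove Theorem~\ref{thm:realization}. Fix $c>0$. Since $\phi$ is continuous and vanishes at infinity,
\begin{equation}\label{eq:osc}
\osc(\delta):=\sup\{|\phi(kx)-\phi(x)|:x\in X,\ k\in G_\delta\}\longrightarrow0\qquad(\delta\to0).
\end{equation}
Let $\omega(x)$ be the set of limit points of $g_tx$ as $t\to\infty$. If $\mu^+(x)>0$, then $\omega(x)$ is nonempty and flow-invariant, and $\mu\ge\mu^+(x)$ on $\omega(x)$.

\subsection{Detours}
The hypothesis that a lattice is not trapped enters only through the following lemma.

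\begin{lemma}\label{lem:gap}
Suppose that $x$ is not trapped and $\mu^+(x)>c$. For every $\eps>0$ there is $w\in U\omega(x)\cap Px$ with $\mu(w)>c$ and $\phi(w)<c+\eps$.
\end{lemma}

\begin{proof}
By \eqref{eq:contract}, for all $y\in X$, $p\in P_\delta$ and $u\in U_\delta$ we have
\begin{equation}\label{eq:splice}
\mu(uy)\ge\min\{\mu(y),\ \mu^+(puy)\}-\osc(\delta).
\end{equation}
Consider the flow-invariant set
\[
S=\{w\in U\omega(x)\cap Px:\ \mu(w)>c\}.
\]
It is nonempty. Indeed, take $y\in\omega(x)$ and a time $t\ge0$ with $g_tx=puy$, where $p\in P$ and $u\in U$ are very close to $I$. Then $uy\in S$ by \eqref{eq:splice}.

Suppose that the lemma fails. Then $\phi\ge c+\eps$ on $S$, and hence $\mu\ge c+\eps$ on $S$. Choose $\delta$ with $\osc(\delta)<\eps$. If $w,puw\in S$ with $p\in P_\delta$ and $u\in U_\delta$, then $uw\in U\omega(x)\cap Px$, and $\mu(uw)>c$ by \eqref{eq:splice}. So $S$ is $\delta$-splice-closed. Its closure is compact, $\delta$-splice-closed, and meets $Px$. Thus $x$ is trapped, a contradiction.
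\end{proof}

Call $\Theta$ and $\Theta'$ \emph{equivalent} if $x_{\Theta'}\in Px_\Theta$. This means that
\begin{equation}\label{eq:equiv}
\Theta'=(\ba+\Theta\bc)^{-1}(\bb+\Theta\bd)\quad\text{for some }\begin{pmatrix}\ba&\bb\\ \bc&\bd\end{pmatrix}\in\SL_N(\Z).
\end{equation}
For $R\ge1$, call $\Theta'$ an \emph{$R$-detour} of $\Theta$ if there are an integer $\tau\ge0$ and $q\in P$ such that
\begin{equation}\label{eq:detour}
|\Theta'-\Theta|\le Re^{-\tau},\qquad \phi(g_\tau x_\Theta)\ge1/R,\qquad
g_\tau x_{\Theta'}=q\,g_\tau x_\Theta,\qquad |q|,\,|q^{-1}|\le R .
\end{equation}
This is the analogue of inserting a word of bounded length at some place in a continued fraction. An $R$-detour of $\Theta$ is equivalent to $\Theta$. Every $\Theta$ is an $R$-detour of itself when $R$ is large.

\begin{proposition}\label{prop:detour}
Suppose that $x_\Theta$ is not trapped and $\mu^+(g_{t_0}x_\Theta)>c$, where $t_0\ge0$. Let $\eps>0$. Then there are $R\ge1$, a sequence $\Theta^{(j)}\to\Theta$ of $R$-detours of $\Theta$, and times $s_j\to\infty$, such that
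\[
\mu^+(g_{t_0}x_{\Theta^{(j)}})>c\qquad\text{and}\qquad\phi(g_{s_j}x_{\Theta^{(j)}})<c+\eps .
\]
\end{proposition}

\begin{proof}
Put $x=g_{t_0}x_\Theta$, and let $w$ be given by Lemma~\ref{lem:gap}. Write $w=u(C)y=px$ with $y\in\omega(x)$ and $p\in P$. Choose positive times $\tau_j\to\infty$ with $x_j:=g_{\tau_j}x\to y$. Then
\[
g_{\tau_j}w=(g_{\tau_j}pg_{-\tau_j})x_j\longrightarrow\hat py .
\]

We splice twice. First, $u(C)x_j\to w$. So there are $D_j\to0$ in $M$ and $p_j\to I$ in $P$ with
\[
u(C-D_j)x_j=p_jw .
\]
Second, both $g_{\tau_i}p_jw$ and $g_{\tau_j}w$ tend to $\hat py$ as $\min(i,j)\to\infty$, by \eqref{eq:contract}. So there are $D_{ij}\to0$ in $M$ and $p_{ij}\to I$ in $P$ with
\[
g_{\tau_i}p_jw=u(D_{ij})\,p_{ij}\,g_{\tau_j}w .
\]
Put $w_{ij}=u(-e^{-\tau_i}D_{ij})p_jw$. Then $w_{ij}\to w$ and $g_{\tau_i}w_{ij}=p_{ij}g_{\tau_j}w$. Moreover,
\begin{equation}\label{eq:wij}
w_{ij}=u(C_{ij})x_j=q_{ij}x_j,
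\end{equation}
where
\[
C_{ij}=C-D_j-e^{-\tau_i}D_{ij}\longrightarrow C,\qquad q_{ij}=g_{-\tau_i}\,p_{ij}\,(g_{\tau_j}pg_{-\tau_j})\in P .
\]

Choose $\kappa>0$ with $\min\{\mu(w),\mu^+(x)\}>c+2\kappa$. Then choose $t_1>0$ with $\osc(e^{-t_1}(|C|+1))<\kappa$. We claim that there is $i_0$ such that, for all $i,j\ge i_0$,
\begin{equation}\label{eq:safe}
\phi(w_{ij})<c+\eps,\qquad\text{and}\qquad\phi(g_tw_{ij})>c+\kappa\ \text{ for all }t\ge-\tau_j .
\end{equation}
The first inequality, and the second for $-t_1\le t\le0$, follow from $w_{ij}\to w$. In the other ranges of $t$, use \eqref{eq:contract}, \eqref{eq:osc} and the identities
\[
g_tw_{ij}=
\begin{cases}
u(e^tC_{ij})\,g_{t+\tau_j}x,&-\tau_j\le t\le-t_1,\\
u(-e^{t-\tau_i}D_{ij})\,(g_tp_jg_{-t})\,g_tw,&0\le t\le\tau_i,\\
(g_{t-\tau_i}p_{ij}g_{\tau_i-t})\,g_{t-\tau_i+\tau_j}w,&t\ge\tau_i .
\end{cases}
\]
This proves the claim.

Now fix a large $i\ge i_0$. For large $j$, put $s_j=t_0+\tau_j$ and $\Theta^{(j)}=\Theta+e^{-s_j}C_{ij}$. By \eqref{eq:wij} we have $g_{s_j}x_{\Theta^{(j)}}=w_{ij}$, so \eqref{eq:safe} gives the two required inequalities. Since $i$ is fixed, the matrices $C_{ij}$, $q_{ij}$ and $q_{ij}^{-1}$ stay bounded as $j\to\infty$. Hence \eqref{eq:detour} holds with $\tau=\lceil s_j\rceil$, with $q=g_{\tau-s_j}q_{ij}g_{s_j-\tau}$, and with some $R\ge1/c$ that does not depend on $j$.
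\end{proof}

The next lemma shows that undoing a detour costs only a logarithmic factor in covering numbers. For $\mathcal B\subset M$, let $\mathcal B^R$ be the set of matrices that have an $R$-detour in $\mathcal B$.

\begin{lemma}\label{lem:cover}
For every $R\ge1$ there is $K_R$ with the following property. If $\mathcal B$ is a closed ball of radius $0<r\le1/2$, then $\mathcal B^R$ can be covered by at most $K_R\log(1/r)$ sets of diameter at most $K_Rr$.
\end{lemma}

\begin{proof}
Let $\Xi$ be the centre of $\mathcal B$. Consider $\Theta,\Theta',\tau,q$ satisfying \eqref{eq:detour}, with $\Theta'\in\mathcal B$. If $e^{-\tau}\le r$, then $|\Theta-\Xi|\le(R+1)r$, so one set covers all such $\Theta$. There remain at most $1+\log(1/r)$ values of $\tau$. Fix one of them, and put
\[
y_0=g_\tau x_\Xi,\qquad D=e^\tau(\Theta-\Xi),\qquad D'=e^\tau(\Theta'-\Xi).
\]
Then $|D'|\le1$, $|D|\le R+1$ and $u(D')y_0=qu(D)y_0$. So $h=u(-D')qu(D)$ fixes $y_0$.

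Both $h$ and $y_0=u(-D)g_\tau x_\Theta$ lie in compact sets that depend only on $R$. Write $y_0=g\Z^N$ with $g\in G$ bounded in terms of $R$. Then $g^{-1}hg$ is a bounded integer matrix. So the number of possibilities for $h$ is bounded in terms of $R$.

Suppose that $(\Theta_1,\Theta_1',q_1)$ and $(\Theta_2,\Theta_2',q_2)$ give the same $h$. Then
\[
q_1u(D_1-D_2)=u(D_1'-D_2')q_2 .
\]
Comparing upper right blocks gives $\ba(D_1-D_2)=(D_1'-D_2')\bd$, where $\ba$ is the upper left block of $q_1$ and $\bd$ is the lower right block of $q_2$. Therefore
\[
|\Theta_1-\Theta_2|\le R^2|\Theta_1'-\Theta_2'|\le2R^2r .
\]
So for each $\tau$ and each $h$, one set of diameter at most $2R^2r$ suffices.
\end{proof}

\subsection{Proof of Theorem \ref{thm:realization}}
Put $\mathcal L=\{\Theta\in O:\ell_\phi(\Theta)=c\}$.

\step{Step 1: every $\Theta\in\mathcal S$ is equivalent to a point of $\mathcal S\cap O$.}
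This is the mixing argument of \cite{Kl}. Let $O'$ be an open ball whose closure lies in $O$, and let $\delta$ be small. The sets $\{px_A:p\in P_\delta,\ A\in O'\}$ and $G_\delta x_\Theta$ are open in $X$. The flow is mixing \cite{HM}, so $g_tpx_A=kx_\Theta$ for some $t\ge0$, $p\in P_\delta$, $A\in O'$ and $k\in G_\delta$.

Write $(g_tp^{-1}g_{-t})k=u(D)p'$ with $p'\in P$. Then $D\to0$ and $p'\to I$ as $\delta\to0$. The matrix $\Theta_0=A-e^{-t}D$ satisfies $g_tx_{\Theta_0}=p'x_\Theta$, so it is equivalent to $\Theta$. For small $\delta$ it lies in $O$, and $\ell_\phi(\Theta_0)>c$ by \eqref{eq:contract} and \eqref{eq:osc}.

\step{Step 2: the construction.}
Let $\Theta_0\in\mathcal S\cap O$. Choose $t_0\ge0$ with $\mu^+(g_{t_0}x_{\Theta_0})>c$, and a closed ball $J_0\subset O$ centred at $\Theta_0$. For $k\ge1$ we construct a matrix $\Theta_k$ equivalent to $\Theta_0$, a closed ball $J_k\subset J_{k-1}$ centred at $\Theta_k$ with radius in $(0,1/k]$, and a time $T_k\ge k$, such that
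\[
\mu^+(g_{t_0}x_{\Theta_k})>c,\qquad\phi(g_{T_k}x_\Theta)<c+1/k\quad\text{for all }\Theta\in J_k .
\]
To do this, apply Proposition~\ref{prop:detour} to $\Theta_{k-1}$ with $\eps=1/k$. Take for $\Theta_k$ \emph{any sufficiently late} term of the resulting sequence of $R$-detours, and for $J_k$ \emph{any sufficiently small} closed ball around $\Theta_k$.

The $\Theta_k$ converge to the point $\Theta_\infty$ of $\bigcap_kJ_k$. By continuity, $\phi(g_tx_{\Theta_\infty})\ge c$ for all $t\ge t_0$. Also $\phi(g_{T_k}x_{\Theta_\infty})<c+1/k$ for all $k$. Hence $\Theta_\infty\in\mathcal L$.

\step{Step 3: $\mathcal L$ is uncountable.}
Let $\Xi_1,\Xi_2,\dots$ be points of $\mathcal L$. Since $\ell_\phi(\Theta_k)>c$, we have $\Theta_k\ne\Xi_k$. So we may choose $J_k$ not to contain $\Xi_k$. Then $\Theta_\infty$ differs from every $\Xi_k$.

\step{Step 4: $\dim\mathcal L\ge\dim\mathcal S$.}
Suppose that $\dim\mathcal L<s<\dim\mathcal S$. Then $\mathcal L$ has $s$-dimensional Hausdorff measure zero. So there are closed balls $\mathcal B_i$, with radii $r_i\le1/2$ and $\sum r_i^s<\infty$, such that each point of $\mathcal L$ lies in the interior of $\mathcal B_i$ for infinitely many $i$.

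Let $\mathcal N_R$ be the set of matrices that lie in $\mathcal B_i^R$ for infinitely many $i$. For every $s'>s$ we have $\sum r_i^{s'}\log(1/r_i)<\infty$. So Lemma~\ref{lem:cover} gives $\dim\mathcal N_R\le s$. Let $\mathcal N$ be the set of matrices equivalent to a point of $\mathcal N_1\cup\mathcal N_2\cup\cdots$. The maps \eqref{eq:equiv} are countably many and locally Lipschitz, so $\dim\mathcal N\le s$. Hence $\mathcal S\not\subset\mathcal N$, and by Step 1 there is a point $\Theta_0\in(\mathcal S\cap O)\setminus\mathcal N$.

Since $\Theta_0$ is a detour of itself, it lies in only finitely many of the balls $\mathcal B_i$. Discard these. The interiors of the remaining balls still cover $\mathcal L$.

We now carry out Step 2 so that no $\Theta_k$ lies in any remaining ball. Suppose that this holds for $\Theta_{k-1}$. Let $\Theta^{(j)}\to\Theta_{k-1}$ be the sequence of $R$-detours from which $\Theta_k$ is chosen; we may take $R$ to be an integer. Since $\Theta_{k-1}$ is equivalent to $\Theta_0$, it does not lie in $\mathcal N_R$. So only finitely many of the balls contain an $R$-detour of $\Theta_{k-1}$. These balls are closed and do not contain $\Theta_{k-1}$. Hence $\Theta^{(j)}$ lies in none of the balls when $j$ is large, and we choose $\Theta_k$ accordingly.

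The limit $\Theta_\infty$ belongs to $\mathcal L$ but lies in the interior of none of the remaining balls. This contradiction completes the proof. \qed

\section{The Euclidean plane}

We prove Theorem~\ref{thm:C}. Identify $\R^2\oplus\R$ with $\C\oplus\R$, take $\phi$ as in \eqref{eq:dani}, and put $c_0=2/\sqrt{23}$. Minimizing over $t$ for each lattice vector gives
\[
\mu(x)=\inf_{\xi\in x\setminus\{0\}}|\xi'|^2|\xi''| .
\]
Let $\Lambda\in X$ be the image of $\Z[\vartheta]$ under a complex embedding and the real embedding, scaled to have covolume $1$. Let $Z'\subset Z$ be the group of elements whose upper left block is a Euclidean similarity. Up to sign, these are all the linear maps that preserve $|\xi'|^2|\xi''|$. Put $\mathcal T=Z'\Lambda$.

We use the following classical theorem of Davenport \cite{Dav}, reproved by Mordell \cite{Mordell}; see \cite[Chapter X, \S3]{Cas}.

\begin{theorem}[Davenport]\label{thm:davenport}
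Every $x\in X$ satisfies $\mu(x)\le c_0$. The lattices with $\mu(x)=c_0$ that contain a vector $\xi$ with $|\xi'|^2|\xi''|=c_0$ are exactly those in $\mathcal T$.
\end{theorem}

Multiplication by the unit $\vartheta^{-1}$ is a hyperbolic element of $Z'$ that fixes $\Lambda$. It generates a cocompact subgroup of $Z'$. So $\mathcal T$ is compact, and it is flow-invariant because $g_t\in Z'$. Each lattice in $\mathcal T$ is fixed by a map $(\xi',\xi'')\mapsto(\beta\xi',\vartheta^{-1}\xi'')$ with $\beta\in\C\setminus\R$ and $|\beta|^2=\vartheta$.

\begin{lemma}\label{lem:isolation}
If $y\in\mathcal T$ and $A\in\C\setminus\{0\}$, then $\mu(u(A)y)<c_0$.
\end{lemma}

\begin{proof}
Take $\xi\in y$ with $|\xi'|^2|\xi''|=c_0$. The lattice $u(A)y$ contains the vectors
\[
\bigl(\beta^k\xi'(1+\eps_k),\ \vartheta^{-k}\xi''\bigr),\qquad \eps_k=\frac{A\xi''}{\xi'}(\vartheta\beta)^{-k}\longrightarrow0 .
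\]
So $\mu(u(A)y)\le c_0|1+\eps_k|^2$ for every $k$. Since $\beta$ is not real, the closed group generated by $\beta/|\beta|$ has at least three elements. Hence $\operatorname{Re}\eps_k\le-|\eps_k|/2$ for infinitely many $k\ge0$. For large such $k$ we have $|1+\eps_k|^2\le1-|\eps_k|+|\eps_k|^2<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
If $x_\Theta\in P\Lambda$, then $1,\theta_1,\theta_2$ is a basis of $\Q(\vartheta)$ by Lemma~\ref{lem:pisot}(c). So if the first assertion fails, there are vectors $\Theta_i$ with $\ell(\Theta_i)>c_0-1/i$ and $x_{\Theta_i}\notin P\Lambda$. Choose $T_i$ with $\mu^+(g_{T_i}x_{\Theta_i})>c_0-1/i$, and put
\[
\Omega=\bigcap_{k\ge1}\overline{\{g_tx_{\Theta_i}:\ i\ge k,\ t\ge T_i+k\}} .
\]
This set is nonempty, compact and flow-invariant, and $\phi\ge c_0$ on it. By Theorem~\ref{thm:davenport}, $\mu=c_0$ on $\Omega$. So the minimum of $\phi$ on $\Omega$ is $c_0$. Let $y\in\Omega$ attain it. A shortest vector $\xi$ of $y$ has $|\xi'|^2|\xi''|\le\phi(y)=c_0$, and therefore $|\xi'|^2|\xi''|=c_0$. Thus $y\in\mathcal T$.

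Along a subsequence, there are times $t_i$ with $t_i-T_i\to\infty$ and
\[
g_{t_i}x_{\Theta_i}=p_iu(A_i)y,\qquad p_i\in P,\quad p_i\to I,\quad A_i\to0 .
\]
We have $A_i\ne0$, because $x_{\Theta_i}\notin P\Lambda=P\mathcal T$. Put $s_i=-\log|A_i|$, which tends to $+\infty$. Then
\[
g_{t_i+s_i}x_{\Theta_i}=(g_{s_i}p_ig_{-s_i})\,u(A_i/|A_i|)\,g_{s_i}y .
\]
A limit point of this sequence lies in $\Omega$, and has the form $u(A)y'$ with $|A|=1$ and $y'\in\mathcal T$. This contradicts Lemma~\ref{lem:isolation}, and proves the first assertion.

It follows that $c_H\le c_1<c_0=c_{\max}$. By Theorem~\ref{thm:A}(2), $\LL$ is not an interval. Finally, suppose that a norm lies between $\lambda^{-1}$ and $\lambda$ times the Euclidean norm. Passing to it changes $\ell$, and hence $c_H$ and $c_{\max}$, by a factor of at most $\lambda^2$. So the inequality $c_H<c_{\max}$ persists when $\lambda$ is close to $1$.
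\end{proof}

\end{document}
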